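\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\newcommand{\dc}{\mathbb C}
\newcommand{\dz}{\mathbb Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\hK}{\widehat K}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\centerline{\LARGE\bf Generalized Lam\'e operators and their integrability}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
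\end{center}

\centerline{\bf Abstract}

\begin{quote}
\small We prove the conjecture of Chalykh, Etingof and Oblomkov that every generalized Lam\'e operator, in any number of variables, is algebraically integrable. The same is proved for operators of arbitrary order on an abelian variety, under a boundedness condition on the poles of their powers. For Schr\"odinger operators we also allow arbitrary coupling constants along the mirrors of a finite symmetry group, and obtain complete integrability. This covers the elliptic Calogero--Moser operators of generalized root systems, including the exceptional ones. The main tool is a version over an abelian variety of the conjugacy theorem of A.N.~Parshin (\cite{Pa}) and A.B.~Zheglov (\cite{Zh}).
\end{quote}

\section{Introduction}

In \cite{CEO} O.~Chalykh, P.~Etingof and A.~Oblomkov introduced a class of Schr\"odinger operators in $n$ variables modelled on the Lam\'e operator $\partial^2-\mu(\mu+1)\wp(x)$ with integer $\mu$. These {\it generalized Lam\'e operators} have the form
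\begin{equation}\label{lame}
L=\Delta-\sum_\alpha g_\alpha\,\wp(\alpha(x)).
\end{equation}
Here the $\alpha$ are affine linear functions, the potential is periodic with respect to a lattice of rank $2n$, and along each polar hyperplane it is {\it quasi-invariant}, that is, even up to a prescribed order. They conjectured that all such operators are algebraically integrable: $L$ should lie in a commutative ring of differential operators whose generic joint eigenspace is one-dimensional.

For $n=1$ this is the finite-gap property, established by Gesztesy and Weikard \cite{GW}. For rational and trigonometric potentials the corresponding statement is known in all dimensions, because a Baker--Akhiezer function can be written down (\cite{CFV}, \cite{Ch}). For elliptic potentials the conjecture was proved in \cite{CEO} under the extra assumption that $L$ already belongs to a family of $n$ independent commuting operators. Such families have been constructed for root systems and crystallographic reflection groups (\cite{Cher}, \cite{EFMV}), for the known two-dimensional examples (\cite{CEO}), and for deformations of type $A$ (\cite{Kh}; see \cite{HLNR} for difference operators). We know of no earlier proof that quasi-invariance alone produces them.

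In this paper we prove the conjecture. We use only one consequence of quasi-invariance: all powers of $L$, applied to functions that vanish to high order on the polar divisor, give functions with poles of bounded order. This condition makes sense for operators of any order on any abelian variety, and Theorem~\ref{main1} is proved in that generality. It shows that the centralizer of $L$ is asymptotically as large as the ring of operators with constant coefficients.

A second question concerns non-integer coupling constants. Sergeev and Veselov \cite{SV} attached deformed Calogero--Moser operators to generalized root systems and proved their integrability for the classical series with trigonometric potentials. Berest and Chalykh \cite{BC} proved complete integrability for rational potentials which are symmetric under a Coxeter group and quasi-invariant along the remaining poles. Theorem~\ref{main2} is the elliptic counterpart of their result. It applies to the exceptional systems $D(2,1;\lambda)$, $AB(1,3)$ and $G(1,2)$, whose elliptic integrability was, to our knowledge, open.

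Our starting point is the conjugacy theorem of \cite[Theorem~1]{Zh}, which extends results of Schur and of Parshin \cite{Pa}. There a commuting pair of pseudo-differential operators is brought to a canonical form by one operator $S$, built by successive approximations and unique up to a series with constant coefficients. We use this mechanism in the opposite direction. We are given only $L$, and we build local operators $S$ that differ on overlaps by series with constant coefficients. They produce a global field $R$ of pseudo-differential operators commuting with $L$. The map $P\mapsto[L,P]$ is $R$-linear, and a dimension count over $R$ then forces its kernel to contain many {\it differential} operators.

Several other ingredients have known models. Quasi-periodic conjugating operators for the KP hierarchy appear in the works of Krichever \cite{Kr} and Shiota \cite{Sh}; their relation to $\cD$-modules on an elliptic curve is explained in \cite{BN}. The invariant space in Lemma~\ref{quasi} is due to Chalykh (see \cite{Ch}). Encoding the poles by an ideal in a Cherednik algebra is the method of \cite{BC}, and Lemma~\ref{pbw} is a case of the Poincar\'e--Birkhoff--Witt theorem of \cite{Et}. The local nilpotence of $[L,\cdot\,]$, on which \cite{BC} relies, is not available for elliptic potentials. It is replaced here by the count over $R$.

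\smallskip

The paper is arranged as follows.

In section 2 we fix the notation and state the results.

In section 3 we prove the conjugacy theorem on an abelian variety.

In section 4 we verify its hypotheses, estimate the centralizer of $L$ and deduce the main theorems.

In section 5 we apply them to deformed Calogero--Moser operators.

\smallskip

The proofs use only standard algebraic geometry. No earlier integrability result is assumed.

\section{Generalized Lam\'e operators}

\subsection{General setting}

Let $X=\dc^n/\Gamma$ be an abelian variety, $K$ its field of rational functions, $\partial_i=\partial/\partial x_i$ and $\fD=K[\partial_1,\ldots,\partial_n]$. The principal symbol of $P\in\fD$ is denoted by $\sigma(P)\in K[\xi]$, where $\xi=(\xi_1,\ldots,\xi_n)$. For a space $B$ of operators, $B_m$ is the subspace of operators of order $\le m$, and $\gr B$ is the graded space of their principal symbols.

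For a prime divisor $H\subset X$ let $(\cO_H,\fm_H)$ be its local ring, $\hO_H$ the completion, and $\hK_H$ the fraction field of $\hO_H$. An operator or a symbol is {\it regular along $H$} if its coefficients lie in $\hO_H$.

\begin{defin}[cf. \cite{BEG}, \cite{CEO}]
An operator $L\in\fD$ is {\it completely integrable} if there are algebraically independent commuting operators $L_1=L,L_2,\ldots,L_n\in\fD$. It is {\it algebraically integrable} if, moreover, they lie in a finitely generated commutative algebra $B'\subset\fD$ of dimension $n$ with the following property. For generic $\lambda\in\Spec B'$, the solutions of $b\psi=b(\lambda)\psi$, $b\in B'$, near a generic point of $X$ form a one-dimensional space.
\end{defin}

\begin{defin}
We call $L\in\fD$ {\it normalized} if
$$L=p(\partial)+(\mbox{terms of order}\le d-2),$$
where $p\in\dc[\xi]$ is homogeneous of degree $d\ge2$, and the vectors $v(\xi)=\operatorname{grad}p(\xi)$ do not all lie in the tangent space of one proper abelian subvariety of $X$. We say that $L$ {\it has bounded poles along $H$} if there is $N$ such that
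$$L^k(\fm_H^N)\subset\fm_H^{-N}\quad\mbox{for all }k\ge0.$$
\end{defin}

The last condition is automatic if $L$ is regular along $H$.

Let $\Delta=p(\partial)$ for a nondegenerate complex quadratic form $p$. Every operator $\Delta-u$, $u\in K$, is normalized. A prime divisor $H$ will be called a {\it hyperplane} if it is a translate of an abelian subvariety and its conormal is not isotropic. We then choose affine coordinates $(t,y)$ in which $H$ is locally given by $t=0$ and $\Delta=\partial_t^2+\Delta_y$. Taylor expansion in $t$ identifies $\hO_H$ with $\dc(H)[[t]]$.

\begin{defin}
A function $u\in K$ is {\it quasi-invariant} along a hyperplane $H$ if for some integer $\mu\ge1$
$$u=\mu(\mu+1)t^{-2}+\sum_{j\ge0}u_j(y)t^j,\qquad u_1=u_3=\ldots=u_{2\mu-1}=0.$$
The operator $\Delta-u$ is a {\it generalized Lam\'e operator} if every pole of $u$ is a hyperplane along which $u$ is quasi-invariant.
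\end{defin}

The operators of \cite{CEO} are those of the form (\ref{lame}), with $X$ a power of an elliptic curve.

\begin{lemma}\label{quasi}
If $u$ is quasi-invariant along $H$, then $\Delta-u$ has bounded poles along $H$.
\end{lemma}

{\bf Proof.} Put $C=\dc(H)[[t^2]]$ and $Q=t^{-\mu}C+t^{\mu+1}C$. The operator $\partial_t^2-\mu(\mu+1)t^{-2}$ kills $t^{-\mu}$ and $t^{\mu+1}$, so it preserves $Q$. So does $\Delta_y$. The regular part of $u$ lies in $C+t^{2\mu+1}C$, and multiplication by it also preserves $Q$. It remains to note that $t^\mu\hO_H\subset Q\subset t^{-\mu}\hO_H$. $\Box$

\subsection{Main results}

\begin{theo}\label{main1}
Let $L\in\fD$ be a normalized operator with bounded poles along every prime divisor. Then its centralizer $B$ in $\fD$ is commutative, $\gr B\subset\dc[\xi]$, and
$$\dim B_m=\frac{m^n}{n!}+O(m^{n-1}).$$
The algebra $\gr B$ generates the field $\dc(\xi)$, and $L$ is algebraically integrable.
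\end{theo}

Together with Lemma~\ref{quasi} this gives the conjecture of \cite{CEO}.

\begin{corol}
Every generalized Lam\'e operator is algebraically integrable.
\end{corol}

Now let $W$ be a finite group of automorphisms of the variety $X$ which preserves $\Delta$ and contains no nontrivial translations. Its elements are affine maps, and it acts faithfully on $\dc[\xi]$. A {\it mirror} is a prime divisor fixed pointwise by some $s\in W$, $s\ne1$. The linear part of such an $s$ is an orthogonal map of finite order fixing a subspace of codimension one, hence an orthogonal reflection. So a mirror is a hyperplane, $s$ is determined by it, and $s$ acts by $t\mapsto-t$.

\begin{theo}\label{main2}
Let $L=\Delta-u$ with $u\in K^W$. Suppose that

(a) for each mirror $H$ there is $c_H\in\dc$ such that $u-c_Ht^{-2}$ is regular along $H$;

(b) every other pole of $u$ is a hyperplane along which $u$ is quasi-invariant.

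Then the centralizer $B$ of $L$ in $\fD^W$ is commutative, $\gr B\subset\dc[\xi]^W$, and
$$\dim B_m=\frac{m^n}{n!\,|W|}+O(m^{n-1}).$$
The algebra $\gr B$ generates the field $\dc(\xi)^W$, and $L$ is completely integrable.
\end{theo}

In both theorems the operators $L_1,\ldots,L_n$ will have algebraically independent constant symbols. We do not determine their orders, and we do not claim that $B$ is finitely generated.

\section{The conjugacy theorem on an abelian variety}

In this section $L$ is any normalized operator.

\subsection{Technical tools}

Let $F_j\subset\dc(\xi)$ be the space of homogeneous rational functions of degree $j$, and $F=\bigoplus_jF_j$. For a commutative $\dc$-algebra $C$ with commuting derivations $\partial_1,\ldots,\partial_n$ we define the ring of pseudo-differential operators
$$\Psi(C)=\Big\{\sum_{j\le m}a_j\ \Big|\ m\in\dz,\ a_j\in C\otimes_{\dc}F_j\Big\},\qquad
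a\circ b=\sum_{\gamma\in\dz_{\ge0}^n}\frac1{\gamma!}\,\partial_\xi^\gamma a\cdot\partial^\gamma b.$$
We call $a_j$ the {\it component of degree $j$}. The order and the principal symbol are given by the highest nonzero component. The ring $\Psi(C)$ contains $C[\partial]$ and is complete for the order filtration. The set $G(C)=1+\Psi(C)_{-1}$ is a group. The ring $\Psi(\dc)$ of series with constant coefficients is a field; it plays the role of the field of iterated Laurent series in \cite{Pa}, \cite{Zh}.

Let $\partial_v=\sum_i(\partial p/\partial\xi_i)\,\partial_i$ act on the coefficients of symbols. If $\sigma(L')=p$ and $\ord P=m$, the multiplication rule gives
\begin{equation}\label{bracket}
[L',P]=\partial_v\sigma(P)+(\mbox{terms of order}<m+d-1).
\end{equation}

\begin{lemma}\label{dense}
There is $\xi^0\in\dc^n$ such that the only coherent ideals of $\cO_X$ stable under the constant vector field $v(\xi^0)$ are $0$ and $\cO_X$.
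\end{lemma}

{\bf Proof.} There are countably many proper abelian subvarieties, so we can choose $v(\xi^0)$ outside all their tangent spaces. The zero set of a stable ideal is invariant under the flow of $v(\xi^0)$. The translations preserving this set form an algebraic subgroup whose tangent space contains $v(\xi^0)$. This subgroup is therefore $X$, and the zero set is empty or equal to $X$. $\Box$

\begin{lemma}\label{cousin}
(i) If $g\in\hK_H\otimes F$ has a pole of order $k>0$ along $H$, then $\partial_vg$ has a pole of order $k+1$.

(ii) Let $U\subset X$ be open and affine. For the prime divisors $H$ meeting $U$, let elements $g_H\in\hK_H\otimes F_j$ be given, almost all of them regular. Suppose there is $h\in K\otimes F$ such that every $h-\partial_vg_H$ is regular along $H$. Then there is $g\in K\otimes F_j$ such that every $g-g_H$ is regular along $H$.
\end{lemma}

{\bf Proof.} Let $Z\subset X$ be irreducible of codimension $c\in\{1,2\}$. Let $t_1,\ldots,t_c$ be regular parameters of its local ring, and let $I_Z$ be the $c$-th local cohomology module of that ring. For a divisor, $I_H=K/\cO_H=\hK_H/\hO_H$.

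Filter $I_Z$ by the total order of the pole. The associated graded space has the basis $t_1^{-a_1}\cdots t_c^{-a_c}$, $a_i\ge1$, over $\dc(Z)$. So it is a free module of rank one over the polynomial ring $\dc(Z)[\partial/\partial t_1,\ldots,\partial/\partial t_c]$. On $\gr I_Z\otimes F$ the derivation $\partial_v$ acts as
$$\sum_i(\partial_vt_i)|_Z\,\partial/\partial t_i.$$
This element is nonzero, since otherwise the ideal of $Z$ would be stable under $v(\xi^0)$. The polynomial ring tensored with $F$ is a domain. Hence $\partial_v$ raises the order of the pole by exactly one and is injective on $I_Z\otimes F$. In particular (i) holds.

Since $U$ is smooth and affine, its Cousin complex
$$0\to\cO(U)\to K\to\bigoplus_{\operatorname{codim}H=1}I_H\stackrel{\varepsilon}{\longrightarrow}\bigoplus_{\operatorname{codim}Z=2}I_Z$$
is exact (\cite[Ch.~IV, \S2]{Ha}). Its maps commute with derivations, by functoriality. Tensor it with $F$, and let $\bar g$ be the collection of polar parts of the $g_H$. By assumption $\partial_v\bar g$ is the image of $h$, so $\partial_v\varepsilon(\bar g)=0$. By injectivity $\varepsilon(\bar g)=0$, and exactness gives $g$. $\Box$

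\subsection{Global conjugation}

\begin{theo}\label{conj}
Suppose that for every prime divisor $H$ we are given $S_H\in G(\hK_H)$ with $S_H^{-1}LS_H\in\Psi(\hO_H)$, and that $S_H=1$ for almost all $H$. Let $R$ be the centralizer of $L$ in $\Psi(K)$. Then

(i) there is an isomorphism $\iota:\Psi(\dc)\to R$ preserving orders and principal symbols;

(ii) $S_H^{-1}RS_H\subset\Psi(\hO_H)$ for every $H$.
\end{theo}

{\bf Proof.} {\bf a)} Let $U$ be open and affine. We construct $S_U\in G(K)$ such that $S_H^{-1}S_U\in G(\hO_H)$ for all $H$ meeting $U$.

Suppose that $S\in G(K)$ is such that, for all these $H$, the components of $S_H^{-1}S$ of degree $>-k$ are regular along $H$. For $k=1$ we can take $S=1$. Let $S'_H\in G(\hO_H)$ be the sum of these components, and let $g_H$ be the component of degree $-k$. Almost all $g_H$ are regular, and
$$S=S_HS'_H(1+g_H+\ldots),$$
where dots denote terms of lower order. The operator $L_H=(S_HS'_H)^{-1}L(S_HS'_H)$ is regular along $H$ and has symbol $p$. By (\ref{bracket}),
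$$S^{-1}LS=L_H+\partial_vg_H+(\mbox{terms of order}<d-1-k).$$
So Lemma~\ref{cousin}(ii) applies, with $h$ the component of $S^{-1}LS$ of degree $d-1-k$. It gives $g\in K\otimes F_{-k}$, and $S(1-g)$ satisfies our assumption with $k+1$ in place of $k$. These approximations converge to $S_U$.

{\bf b)} Cover $X$ by finitely many small balls $U_i$, each contained in an affine open set, and let $S_i$ be the operator constructed for that set. The coefficients of $S_i^{-1}S_j$ have no poles along any divisor meeting $U_i\cap U_j$, so they are holomorphic there. We look for $T_i\in G(\cO^{an}(U_i))$ such that all operators $(S_iT_i)^{-1}S_jT_j$ have locally constant coefficients.

Suppose we have reached
$$(S_iT_i)^{-1}S_jT_j=C_{ij}(1+g_{ij}+\ldots),\qquad g_{ij}\in\cO^{an}(U_i\cap U_j)\otimes F_{-k},$$
where $(C_{ij})$ is a locally constant cocycle with values in the abelian group $G(\dc)$. For $k=1$ we can take $T_i=C_{ij}=1$. Then $(g_{ij})$ is an additive cocycle. Our cover computes both $H^1(X,\dc)$ and $H^1(X,\cO^{an})$, and the first group maps onto the second by Hodge theory. Hence
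$$g_{ij}=c_{ij}+f_i-f_j,$$
where $(c_{ij})$ is a locally constant cocycle with values in $F_{-k}$ and $f_i\in\cO^{an}(U_i)\otimes F_{-k}$. Replacing $T_i$ by $T_i(1+f_i)$ and $C_{ij}$ by $C_{ij}\exp(c_{ij})$, we pass from $k$ to $k+1$. In the limit we get the required $T_i$.

{\bf c)} For $f\in\Psi(\dc)$ the operators $(S_iT_i)f(S_iT_i)^{-1}$ agree on overlaps, because $f$ commutes with the $C_{ij}$. Their coefficients are meromorphic on $X$, hence rational. This defines a homomorphism $\iota:\Psi(\dc)\to\Psi(K)$ preserving orders and symbols. Put
$$R'=\{P\in\Psi(K)\mid S_H^{-1}PS_H\in\Psi(\hO_H)\mbox{ for all }H\}.$$
The operator $S_i^{-1}\iota(f)S_i=T_ifT_i^{-1}$ is holomorphic on $U_i$, so $\iota(f)\in R'$ by a).

The symbol of any $P\in R'$ has no poles, so it lies in $F$. Then $P-\iota(\sigma(P))$ is an element of $R'$ of lower order. Repeating this, we obtain $R'=\iota(\Psi(\dc))$. In particular $R'$ is commutative. It contains $L$, so $R'\subset R$.

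Conversely, if $P\in R$, then $\partial_v\sigma(P)=0$ by (\ref{bracket}), and $\sigma(P)$ has no poles by Lemma~\ref{cousin}(i). The same subtraction shows that $P\in\iota(\Psi(\dc))$. Thus $R=R'$. $\Box$

\section{Existence of commuting operators}

We prove Theorems~\ref{main1} and \ref{main2} together. In the situation of Theorem~\ref{main1} put $W=\{1\}$; then there are no mirrors. In both situations $L$ has bounded poles along every prime divisor that is not a mirror. Let
$$\pi:X\to Y=X/W,\qquad A=\dc[\xi]^W.$$
The variety $Y$ is projective.

\subsection{The mirrors}

For $W=\{1\}$ this subsection can be skipped: the sheaf $\cD$ below is then the usual sheaf of differential operators.

For a mirror $H$ put $L_0=\partial_t^2-c_Ht^{-2}$ and $\theta=t\partial_t$. Let $\cU_H$ be the left $\dc(H)[[t^2]]$-module spanned by the operators $\partial_y^\beta\theta^eL_0^j$, where $e\in\{0,1\}$ and $j\ge0$. Since $u$ is even in $t$, we have $L\in\cU_H$.

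\begin{lemma}\label{mirror}
The set $\cU_H$ is a ring, and there is $S_H\in G(\hK_H)$ with $S_H^{-1}\cU_HS_H\subset\Psi(\hO_H)$. In particular the symbols of the elements of $\cU_H$ are regular along $H$.
\end{lemma}

{\bf Proof.} Choose numbers $\mu_H$, constant on $W$-orbits of mirrors, with $\mu_H(\mu_H+1)=c_H$. Let $s$ be the reflection in $H$ and $\nabla=\partial_t+\mu_Ht^{-1}s$. Let $\cH_H$ be the ring generated by $\hO_H$, the $\partial_y$, $s$ and $\nabla$. We have $s\nabla=-\nabla s$ and $[\nabla,\hO_H]\subset\hO_H+\hO_Hs$. So $\cH_H$ is spanned by the elements $f\partial_y^\beta\nabla^js^e$, $f\in\hO_H$. The centralizer of $s$ is spanned by those in which $f$ has the parity of $j$. On even functions $\nabla^2=L_0$ and $t\nabla=\theta+\mu_H$. Thus $\cU_H$ is the restriction of this centralizer to even functions, and it is a ring.

Define
$$S_H=\sum_{j\ge0}a_jt^{-j}\partial_t^{-j},\qquad a_0=1,\quad 2(j+1)a_{j+1}=(j(j+1)-c_H)a_j.$$
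Then $L_0S_H=S_H\partial_t^2$, and $S_H$ commutes with $\theta$, the $\partial_y$ and $\dc(H)$. From $t^2L_0=\theta^2-\theta-c_H$ we get
$$S_H^{-1}t^2S_H=(\theta^2-\theta-c_H)\partial_t^{-2}\in\Psi(\hO_H).$$
So $S_H^{-1}fS_H$ is regular for $f\in\dc(H)[t^2]$. If $f\in t^{2k}\hO_H$, the component of $S_H^{-1}fS_H$ of degree $-j$ has coefficients in $t^{2k-j}\hO_H$. By truncation, $S_H^{-1}fS_H$ is therefore regular for all $f\in\dc(H)[[t^2]]$. $\Box$

Define a sheaf of rings $\cD\supset\cO_Y$ on $Y$ as follows. Its sections over an open set $Y'$ are the operators $P\in\fD^W$ such that, for each prime divisor $H$ meeting $\pi^{-1}(Y')$, we have $P\in\cU_H$ if $H$ is a mirror and $P\in\cO_H[\partial]$ otherwise.

\begin{lemma}\label{pbw}
We have $\gr\cD=(\pi_*\cO_X[\xi])^W$. In particular each $\cD_m$ is a coherent right $\cO_Y$-module.
\end{lemma}

{\bf Proof.} The symbols of sections of $\cD$ are invariant and have no poles. This gives one inclusion.

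Let $U$ be the preimage of an affine open subset of $Y$. The mirrors of a fixed $s\in W$ are smooth and disjoint. So there are $a_{i,s}\in K$ whose poles on $U$ lie on these mirrors, with polar part $\mu_H\partial_i(t)/t$ along $H$. Put $\nabla_i=\partial_i+\sum_sa_{i,s}s$. For $a\in\cO(U)$ the map
$$K^W\to K^W,\qquad\varphi\mapsto\sum_{w\in W}w(a\nabla_{i_1}\cdots\nabla_{i_m}\varphi)$$
is given by an operator $P\in\fD^W_m$. Its component of degree $m$ is $\sum_ww(a\xi_{i_1}\cdots\xi_{i_m})$, and on $U$ it has poles only along mirrors. It suffices to show that $P\in\cU_H$ for each mirror $H$ meeting $U$.

Let $s$ be the reflection in $H$. Embed $K$ in the product of the fields $\hK_{wH}$ taken over coset representatives $w$ of $W/\langle s\rangle$, and identify each factor with $\hK_H$ by means of $w$. The actions of $W$, $\cO(U)$ and the $\nabla_i$ are then given by matrices over $\cH_H$. An invariant $\varphi$ becomes the vector $(\varphi,\ldots,\varphi)$. Hence there is $h\in\cH_H$ with $P\varphi=h\varphi$ for all $\varphi\in K^W$. Both $\varphi$ and $P\varphi$ are even, so we may replace $h$ by $(h+shs)/2$. Thus $P$ agrees on $K^W$ with an element of $\cU_H$. A differential operator is determined by its action on $K^W$, so $P\in\cU_H$. $\Box$

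\subsection{The module generated by the powers of $L$}

Call $H$ {\it special} if it is a pole of $L$ and is not a mirror. Fix one $N$ that serves in the definition of bounded poles for all special $H$. Choose an effective ample Cartier divisor $\Theta$ on $Y$ such that $\pi^*\Theta$ contains each special $H$ with multiplicity at least $N$. Inside the constant sheaf $\fD^W$ put
$$\cP=\sum_{k\ge0}L^k\,\cO_Y(-\Theta)\,\cD.$$
This is a right $\cD$-module, quasi-coherent as a right $\cO_Y$-module, and $L\cP\subset\cP$. We filter it by the order of operators.

\begin{prop}\label{module}
(i) There is a nonzero homogeneous $\delta\in A$ with $\delta\gr\cD\subset\gr\cP\subset\gr\cD$.

(ii) For every $H$ there are $S_H,T_H\in G(\hK_H)$, equal to $1$ for almost all $H$, such that $S_H^{-1}LS_H\in\Psi(\hO_H)$ and the stalk of $\cP$ at the generic point of $\pi(H)$ lies in $S_H\Psi(\hO_H)T_H$.
\end{prop}

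{\bf Proof.} 1) We show that the symbols of the stalk at $\pi(H)$ are regular along $H$. If $H$ is a mirror, the stalk lies in $\cU_H$. If $H$ is neither a mirror nor special, it lies in $\cO_H[\partial]$. If $H$ is special, it lies in
$$\cP_H=\sum_kL^k\,\fm_H^N\,\cO_H[\partial].$$
The elements of $\cP_H$ map $\cO_H$ into $\fm_H^{-N}$, so all their coefficients lie in $\fm_H^{-N}$. The map $P\mapsto LP-Pp(\partial)$ preserves $\cP_H$. Since $L$ is normalized, it induces $\partial_v$ on symbols. If some $\sigma(P)$, $P\in\cP_H$, had a pole, Lemma~\ref{cousin}(i) would give elements of $\cP_H$ with poles of arbitrarily high order. So all symbols of $\cP_H$ are regular. Hence $\gr\cP$ is an ideal of $\gr\cD$.

2) This ideal is stable under $\partial_v$. Indeed, let $L'$ be a local section of $\cD$ with symbol $p$, and let $\ell$ be the component of $L-L'$ of degree $d-1$. It is regular along the mirrors because $L-L'\in\cU_H$, and along the other divisors because $L$ is normalized. So $\ell\in\gr\cD$. For a section $P$ of $\cP$ of order $m$, the section $LP-PL'$ has order $\le m+d-1$, and its component of that degree is $\partial_v\sigma(P)+\ell\sigma(P)$. Hence $\partial_v\sigma(P)\in\gr\cP$.

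3) Let $J\subset\cO_X[\xi]$ be the ideal generated by $\gr\cP$. It is stable under $\partial_v$ and contains the local equations of $\pi^*\Theta$. By Lemma~\ref{dense}, the substitution $\xi=\xi^0$ turns it into the unit ideal. So the zero set of $J$ in $X\times\dc^n$ misses $X\times\{\xi^0\}$. Since $X$ is complete, the image of this set in $\dc^n$ is a proper closed cone. By the Nullstellensatz $J$ contains a nonzero homogeneous polynomial in $\xi$. Let $\delta\in A$ be the product of its $W$-translates. Averaging over $W$ shows that $J^W=\gr\cP$, which proves (i).

4) For a mirror take $S_H$ from Lemma~\ref{mirror} and $T_H=S_H^{-1}$. If $H$ is neither a mirror nor special, take $S_H=T_H=1$.

Let $H$ be special. By (i) there is $P\in\cP_H$ with $\sigma(P)=\delta$. Put $S_H=P\delta(\partial)^{-1}$ and $T_H=1$. Given $Q\in\cP_H$, by 1) we can choose $Q'\in\cO_H[\partial]$ with the same symbol. Then $Q_1=Q\delta(\partial)-PQ'$ lies in $\cP_H$, and
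$$Q=PQ'\delta(\partial)^{-1}+Q_1\delta(\partial)^{-1},\qquad\ord(Q_1\delta(\partial)^{-1})<\ord Q.$$
Applying the same step to $Q_1$ and continuing, we get $Q\in P\Psi(\cO_H)=S_H\Psi(\cO_H)$. Taking $Q=LP$ gives $S_H^{-1}LS_H\in\Psi(\cO_H)$. $\Box$

Now Theorem~\ref{conj} applies. The group $W$ acts on $\Psi(K)$ by affine changes of variables and preserves the centralizer $R$. So $R^W$ is a field, complete for the order filtration, and averaging gives $\gr R^W=F^W$. The centralizer $B$ of $L$ in $\fD^W$ lies in $R^W$. Therefore {\it $B$ is commutative and $\gr B\subset A$.}

\subsection{The size of the centralizer}

For a graded space $M$ let $h_M(m)$ be the total dimension of its pieces of degree $\le m$. If $M$ is a finitely generated torsion-free graded $A$-module of rank $\rho$, then
\begin{equation}\label{hilbert}
h_M(m)=\rho\,\frac{m^n}{n!\,|W|}+O(m^{n-1}).
\end{equation}
Indeed, $M$ lies between two free graded modules of rank $\rho$, so $h_M=\rho h_A+O(m^{n-1})$. The case $M=\dc[\xi]$, $\rho=|W|$, then determines $h_A$.

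\begin{prop}\label{count}
We have $\dim B_m=m^n/(n!\,|W|)+O(m^{n-1})$.
\end{prop}

{\bf Proof.} The upper bound follows from $\gr B\subset A$. We prove the lower bound.

1) By Proposition~\ref{module}(i), $\gr\cP$ defines a coherent sheaf on $Y\times\Spec A$, which is projective over $A$. By Serre's vanishing theorem there is one $l\ge1$ such that $H^1(Y,\gr_m\cP\otimes\cO_Y(l\Theta))=0$ for all $m$. Put
$$\fP=H^0(Y,\cP\cdot\cO_Y(l\Theta))\subset\fD^W.$$
Note that $1\in\fP$. By induction on $m$, the sheaves $\cP_m\cdot\cO_Y(l\Theta)$ have no first cohomology. Hence $\gr\fP=H^0(Y,\gr\cP\otimes\cO_Y(l\Theta))$.

Let $E=H^0(X,\cO_X(l\pi^*\Theta))\subset K$ and $M=(E\otimes\dc[\xi])^W$, and let $\rho$ be the rank of the $A$-module $M$. Then $\delta M\subset\gr\fP\subset M$, so
\begin{equation}\label{source}
\dim\fP_m=\rho\,\frac{m^n}{n!\,|W|}+O(m^{n-1}).
\end{equation}

2) Consider the left $R^W$-vector space $R^W\fP\subset\Psi(K)^W$ spanned by $\fP$. Let $f$ be a local equation of $\Theta$ at the generic point of $\pi(H)$. By Theorem~\ref{conj}(ii) and Proposition~\ref{module}(ii),
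$$R^W\fP\subset S_H\Psi(\hO_H)T_Hf^{-l}.$$
This holds for every $H$. So the symbols of all elements of $R^W\fP$ lie in $(E\otimes F)^W=F^WM$.

Choose $P_1=1,P_2,\ldots,P_\rho\in\fP$ whose symbols form a basis of $F^WM$ over $F^W$. We can lower the order of any element of $R^W\fP$ by subtracting a left $R^W$-linear combination of the $P_i$. Since $R^W$ is complete, every $P\in\fP$ is equal to $\sum_ir_iP_i$ with $r_i\in R^W$. The $r_i$ and $P_1$ commute with $L$, so
$$[L,P]=\sum_{i=2}^{\rho}r_i\,[L,P_i].$$

3) It follows that any $\rho$ elements of $[L,\fP]$ are linearly dependent over the field $R^W$. The terms of highest order in such a relation give a relation over $F^W$ between their symbols. So $\gr[L,\fP]$ generates an $A$-module $M'\subset K[\xi]$ of rank at most $\rho-1$.

This module is finitely generated. Indeed, let $E'\subset K$ be the finite-dimensional space spanned by the coefficients of a maximal $A$-independent subset of $M'$. Then $M'\subset K[\xi]\cap(E'\otimes\dc(\xi))=E'\otimes\dc[\xi]$. By (\ref{hilbert}),
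\begin{equation}\label{target}
\dim\,[L,\fP_m]\le h_{M'}(m+d)\le(\rho-1)\frac{m^n}{n!\,|W|}+O(m^{n-1}).
\end{equation}
The kernel of the map $P\mapsto[L,P]$ on $\fP_m$ lies in $B_m$. Subtracting (\ref{target}) from (\ref{source}) gives the lower bound. $\Box$

\subsection{Integrability}

{\bf Proof of Theorems~\ref{main1} and \ref{main2}.} It remains to prove the last sentence of each theorem.

1) Let $a\in A$ be nonzero and homogeneous. By Proposition~\ref{count} and (\ref{hilbert}), both $\gr B$ and $a\gr B$ have codimension $O(m^{n-1})$ in the part of $A$ of degree $\le m$. So they have a nonzero intersection, and $a$ is a quotient of two homogeneous elements of $\gr B$. Thus $\gr B$ generates $\dc(\xi)^W$.

Complete $p$ to a transcendence basis of this field by homogeneous elements of $\gr B$. They are the symbols of commuting operators $L_1=L,L_2,\ldots,L_n$, which are algebraically independent because their symbols are. This proves Theorem~\ref{main2}.

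2) Let $W=\{1\}$. The commutative domain $K\otimes B$ acts on $\fD$ by $(a\otimes b)*P=aPb$. A basis of $B$ compatible with the filtration has linearly independent constant symbols, so it is linearly independent over $K$. Hence the map $q\mapsto q*1$ is injective, and $KB_m$ has codimension $O(m^{n-1})$ in $\fD_m$ over $K$. For large $m$ the $K$-linear map
$$K\otimes B_m\to(\fD_{m+1}/KB_{m+1})^n,\qquad q\mapsto(q*\partial_1,\ldots,q*\partial_n)$$
therefore has a nonzero kernel. We obtain $q\ne0$ and $q_1,\ldots,q_n$ in $K\otimes B$ with
$$q*\partial_i=q_i*1.$$

Let $B'\subset B$ be generated by $L_1,\ldots,L_n$ and the finitely many operators occurring in $q,q_1,\ldots,q_n$. It is a domain, and its dimension is $n$ because $\dim B_m=O(m^n)$. Regard $q$ and the $q_i$ as rational functions on $X\times\Spec B'$. A joint eigenfunction $\psi$ with eigenvalue $\lambda$ satisfies
$$q(x,\lambda)\,\partial_i\psi=q_i(x,\lambda)\,\psi,\qquad i=1,\ldots,n.$$
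So for generic $\lambda$ the joint eigenspace has dimension at most one.

3) We check that it is nonzero. Let $K'$ be the fraction field of $K\otimes B'$. Left multiplication by the $\partial_i$ extends to a flat connection on $\fD\otimes_{K\otimes B'}K'$. The image $e$ of $1$ is nonzero, because $q\mapsto q*1$ is injective. It satisfies $\partial_ie=(q_i/q)e$, and $be=(1\otimes b)e$ for $b\in B'$. Hence the form $\omega=\sum_i(q_i/q)\,dx_i$ is closed in $x$, and for generic $\lambda$ the function $\psi=\exp\int\omega$ satisfies $b\psi=b(\lambda)\psi$ for all $b\in B'$. This proves Theorem~\ref{main1}. $\Box$

\section{Deformed elliptic Calogero--Moser operators}

Let $\wp$ have period lattice $\Omega$, and write $p(\xi)=(\xi,\xi)$. Let $\Lambda$ be the lattice spanned by a basis of linear forms on $\dc^n$, and put $\Gamma=\{x\mid\Lambda(x)\subset\Omega\}$. Let $\cR=-\cR$ be a finite subset of $\Lambda\setminus\{0\}$, divided into {\it real} and {\it imaginary} roots. Consider
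\begin{equation}\label{cm}
L=\Delta-\sum_{\beta\in\cR/\pm}g_\beta\,\wp(\beta(x)).
\end{equation}

\begin{corol}\label{roots}
Suppose that each real root $\beta$ is non-isotropic with $2(\beta,\Lambda)\subset(\beta,\beta)\dz$, and that the reflections in the real roots generate a finite group $W$ preserving $L$. Suppose that each imaginary root $\alpha$ is primitive in $\Lambda$, is not proportional to any root other than $\pm\alpha$, has $g_\alpha=2(\alpha,\alpha)$, and satisfies
\begin{equation}\label{locus}
\sum_{\beta\in\cR\cap(\gamma+\dz\alpha)}g_\beta\,(\alpha,\beta)=0\qquad\mbox{for all }\gamma\in\Lambda.
\end{equation}
Then the operator (\ref{cm}) is completely integrable.
\end{corol}

{\bf Proof.} The poles of the term of a real root are fixed pointwise by its reflection. Condition (a) of Theorem~\ref{main2} is clear from the form of the potential. The term of an isotropic imaginary root is zero. Any other imaginary root $\alpha$ gives one polar hyperplane, with $\mu=1$. On it the coefficient $u_1$ is proportional to $\sum_{\beta\ne\pm\alpha}g_\beta(\alpha,\beta)\wp'(\beta(x))$, which vanishes by (\ref{locus}). So condition (b) holds. $\Box$

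\medskip

In the first three examples $\Lambda$ is spanned by the roots, and $W$ is transitive on the imaginary roots. So it suffices to check (\ref{locus}) for one $\alpha$. We list, up to sign, the classes modulo $\alpha$ that contribute, omitting the trivial class $\{\pm\alpha\}$. Each consists of two roots whose contributions cancel.

\medskip

{\bf Example 1: $D(2,1;\lambda)$.} Let $e_1,e_2,e_3$ be orthogonal, with $(e_i,e_i)=\lambda_i\ne0$, and put $a=\lambda_1+\lambda_2+\lambda_3$. The imaginary roots are $\pm e_1\pm e_2\pm e_3$. The real roots are $\pm2e_i$, with
$$g_{2e_i}=a(a-2\lambda_i)/\lambda_i.$$
For $\alpha=e_1+e_2+e_3$ the classes are $\{2e_i,\,2e_i-\alpha\}$.

\medskip

{\bf Example 2: $AB(1,3)$.} Let $e_1,\ldots,e_4$ be orthogonal, with $(e_i,e_i)=1$ for $i\le3$ and $(e_4,e_4)=\kappa\ne0$. The imaginary roots are $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. The real roots are $\pm e_i$, $\pm e_i\pm e_j$ ($i,j\le3$, $i\ne j$) and $\pm e_4$, with
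$$g_{e_i}=\frac{(\kappa+1)(\kappa+3)}4,\qquad g_{e_i\pm e_j}=\frac{(\kappa-1)(\kappa+3)}8,\qquad g_{e_4}=\frac{9-\kappa^2}{4\kappa}.$$
For $\alpha=\frac12(e_1+e_2+e_3+e_4)$ the classes are $\{\beta,\beta-\alpha\}$ with $\beta=e_i,\ e_i+e_j,\ e_4$.

\medskip

{\bf Example 3: $G(1,2)$.} Let $e_1+e_2+e_3=0$, with $(e_i,e_i)=2$ and $(e_i,e_j)=-1$ for $i\ne j$. Let $e$ be orthogonal to the $e_i$, with $(e,e)=\kappa\ne0$. The imaginary roots are $\pm e\pm e_i$. The real roots are $\pm e_i$, $e_i-e_j$, $\pm e$ and $\pm2e$, with
$$g_{e_i}=2(\kappa+1)(\kappa+2),\quad g_{e_i-e_j}=\frac{2(\kappa-1)(\kappa+2)}3,\quad g_e=\frac{2g_{e_i}}\kappa,\quad g_{2e}=\frac{4-\kappa^2}\kappa.$$
For $\alpha=e+e_1$ the classes are $\{e_1,-e\}$, $\{e_1-e,-2e\}$, $\{e+e_2,\,e_2-e_1\}$, $\{e-e_2,\,e_3\}$, and those obtained by exchanging the indices $2$ and $3$.

\medskip

Thus the three exceptional elliptic operators are completely integrable for all the indicated values of the parameters.

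\medskip

{\bf Example 4: the classical series.} Let $\kappa\ne0$ and $\Delta=\sum_i\partial_{x_i}^2+\kappa\sum_j\partial_{y_j}^2$. Let $\omega_0,\ldots,\omega_3$ represent $\frac12\Omega/\Omega$. With summation over both signs, put
\begin{multline*}
u=2\kappa(\kappa+1)\sum_{i<i'}\wp(x_i\pm x_{i'})+2(1+\kappa^{-1})\sum_{j<j'}\wp(y_j\pm y_{j'})\\
+2(1+\kappa)\sum_{i,j}\wp(x_i\pm y_j)+\sum_{i,\nu}a_\nu\wp(x_i+\omega_\nu)+\sum_{j,\nu}b_\nu\wp(y_j+\omega_\nu).
\end{multline*}
Take for $W$ the group of signed permutations of the $x_i$ and, separately, of the $y_j$. All poles other than $x_i=\pm y_j$ are mirrors.

Apply the normal derivative $\partial_{x_1}-\kappa\partial_{y_1}$ to $u-2(1+\kappa)\wp(x_1-y_1)$ and set $y_1=x_1$. The terms involving a third variable cancel in pairs. There remains
$$\sum_\nu(a_\nu-\kappa b_\nu)\wp'(x_1+\omega_\nu)+2(1-\kappa^2)\wp'(2x_1).$$
Since $8\wp'(2x)=\sum_\nu\wp'(x+\omega_\nu)$, this vanishes if
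$$a_\nu-\kappa b_\nu=(\kappa^2-1)/4,\qquad\nu=0,\ldots,3.$$
Under this condition Theorem~\ref{main2} shows that the deformed Inozemtsev operator $\Delta-u$ is completely integrable, for any numbers of variables $x_i$ and $y_j$. The deformed operators of type $A$ are obtained by keeping only the terms that depend on differences of two variables. For them the same cancellation applies, with $W$ a product of two symmetric groups.

\begin{thebibliography}{99}

\bibitem{BN} D.~Ben-Zvi, T.~Nevins, {\it From solitons to many-body systems}, Pure Appl. Math. Q. 4 (2008).

\bibitem{BC} Yu.~Berest, O.~Chalykh, {\it Deformed Calogero--Moser operators and ideals of rational Cherednik algebras}, Comm. Math. Phys. 400 (2023).

\bibitem{BEG} A.~Braverman, P.~Etingof, D.~Gaitsgory, {\it Quantum integrable systems and differential Galois theory}, Transform. Groups 2 (1997).

\bibitem{Ch} O.~Chalykh, {\it Algebro-geometric Schr\"odinger operators in many dimensions}, Philos. Trans. R. Soc. A 366 (2008).

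\bibitem{CEO} O.~Chalykh, P.~Etingof, A.~Oblomkov, {\it Generalized Lam\'e operators}, Comm. Math. Phys. 239 (2003).

\bibitem{CFV} O.~Chalykh, M.~Feigin, A.~Veselov, {\it Multidimensional Baker--Akhiezer functions and Huygens' principle}, Comm. Math. Phys. 206 (1999).

\bibitem{Cher} I.~Cherednik, {\it Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation}, Comm. Math. Phys. 169 (1995).

\bibitem{Et} P.~Etingof, {\it Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).

\bibitem{EFMV} P.~Etingof, G.~Felder, X.~Ma, A.~Veselov, {\it On elliptic Calogero--Moser systems for complex crystallographic reflection groups}, J. Algebra 329 (2011).

\bibitem{GW} F.~Gesztesy, R.~Weikard, {\it Picard potentials and Hill's equation on a torus}, Acta Math. 176 (1996).

\bibitem{HLNR} M.~Halln\"as, E.~Langmann, M.~Noumi, H.~Rosengren, {\it Higher order deformed elliptic Ruijsenaars operators}, Comm. Math. Phys. 392 (2022).

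\bibitem{Ha} R.~Hartshorne, {\it Residues and Duality}, Lecture Notes in Math. 20, Springer, 1966.

\bibitem{Kh} L.A.~Khodarinova, {\it Quantum integrability of the deformed elliptic Calogero--Moser problem}, J. Math. Phys. 46 (2005).

\bibitem{Kr} I.M.~Krichever, {\it Elliptic solutions of the Kadomtsev--Petviashvili equation and integrable systems of particles}, Funct. Anal. Appl. 14 (1980).

\bibitem{Pa} A.N.~Parshin, {\it On a ring of formal pseudo-differential operators}, Proc. Steklov Inst. Math. 224 (1999).

\bibitem{SV} A.N.~Sergeev, A.P.~Veselov, {\it Deformed quantum Calogero--Moser problems and Lie superalgebras}, Comm. Math. Phys. 245 (2004).

\bibitem{Sh} T.~Shiota, {\it Characterization of Jacobian varieties in terms of soliton equations}, Invent. Math. 83 (1986).

\bibitem{Zh} A.B.~Zheglov, {\it Two dimensional KP systems and their solvability}, arXiv preprint, 2005.

\end{thebibliography}

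\end{document}
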